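\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theor}{\sc Theorem}[section]
\newtheorem{utver}[theor]{\sc Proposition}
\newtheorem{lemma}[theor]{\sc Lemma}
\newtheorem{problem}[theor]{\sc Problem}
\theoremstyle{definition}
\newtheorem{defin}[theor]{\sc Definition}
\newtheorem{exa}[theor]{\sc Example}
\newtheorem{rem}[theor]{\sc Remark}
\newtheorem{quest}[theor]{\sc Question}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Trop}{Trop}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\CC{({\mathbb C}^\star)}
\def\En{\mathcal E}
\def\eps{\varepsilon}

\begin{document}

\begin{center}
{\Large\sc A nonlinear Hodge index theorem: dual graphs, buildings and tropical surfaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{2ex}

\begin{quote}\small
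{\sc Abstract.} The Hodge index theorem says that the dual graph of a nef divisor on a surface has spectral gap at least one. We prove that, over $\C$, this remains true with the same constant for maps from the dual graph to any Euclidean building or symmetric space. This gives homogeneous inequalities between intersection numbers of curves that hold on all complex surfaces, do not follow from the Hodge index theorem, and fail in every positive characteristic.

As a consequence, curves of self-intersection $-c$ can have a $k$-regular dual graph of girth $g$ only if $c\geqslant k\cos(2\pi/g)$. This is asymptotically sharp, while the Hodge index theorem allows $c=2\sqrt{k-1}$ for Ramanujan graphs.

We also obtain an Alexandrov--Fenchel inequality for maps from tropical surfaces to buildings. It shows that, starting from $\R^4$, a fan may satisfy the Hodge index theorem without being even a limit of rescaled tropicalizations.
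\end{quote}

\tableofcontents

Unless stated otherwise, varieties are complex, ambient surfaces are smooth, connected and projective, and CAT(0) spaces are complete.

\section{Introduction}

The Hodge index theorem has two uses in combinatorial algebraic geometry:

-- if a combinatorial object comes from a variety, the theorem proves inequalities for it;

-- if the object violates these inequalities, it cannot come from a variety.

For tropical fans, both uses appear in Esterov's work on engineered complete intersections \cite[Section 4.2]{est}. He proves the Hodge index theorem and the Alexandrov--Fenchel inequality for the tropicalization of an irreducible surface, and asks which other fans satisfy them. (Connectedness away from the origin does not suffice for the former, by an example of Babaee and Huh \cite{bh}.)

This obstruction is homogeneous and closed, and does not involve the canonical class. So, together with a fan or an intersection matrix, it rules out all of its multiples and everything close to them. In several situations it is the only obstruction of this kind:

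-- for the components of a fiber of a family of curves \cite{win};

-- for homology classes of surfaces in products of projective spaces \cite[Theorem 1.8]{hhmww};

-- for two-dimensional tropical fans in $\R^3$ \cite[Section 4.2]{est}.

In the same direction, Huh \cite{huh} proposed that the class of every matroid is a limit of multiples of classes of irreducible varieties.

\begin{problem}\label{probl}
Are there homogeneous restrictions, beyond the Hodge index theorem and the nonnegativity of intersections of distinct curves, on

1. intersection matrices of curves on a surface;

2. tropical fans of irreducible surfaces?
\end{problem}

We show that there are: one for every Euclidean building, the Hodge index theorem being the case of the real line.

\subsection{The inequality}
Euclidean buildings are understood in the sense of \cite{kl}. They need not be locally finite or related to any field.

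\begin{theor}\label{main}
Let $D_1,\ldots,D_r$ be effective $\R$-divisors on a complex surface, no two of them having a common component, and assume that $H=\sum_iD_i$ is nef. Let $Y$ be a Euclidean building or a symmetric space of noncompact type. Then, for all $x_1,\ldots,x_r\in Y$,
$$\inf_{z\in Y}\ \sum_i(D_i\cdot H)\dist^2(x_i,z)\ \leqslant\ \sum_{i<j}(D_i\cdot D_j)\dist^2(x_i,x_j).\eqno{(*)}$$
\end{theor}

For $Y=\R$ and $H^2>0$, expanding the squares turns $(*)$ into the Hodge index inequality $D^2\,H^2\leqslant(D\cdot H)^2$ for $D=\sum x_iD_i$. In particular, the constant in $(*)$ cannot be improved.

The familiar form of the inequality returns if $Y$ is a cone. The \emph{cone} over a metric space $\Delta$ consists of vectors $y=s\xi$ with $s=|y|\geqslant0$ and $\xi\in\Delta$. Its scalar product and metric are
$$\langle s\xi,s'\xi'\rangle:=ss'\cos\min(\dist_\Delta(\xi,\xi'),\pi),\qquad \dist^2(y,y'):=|y|^2+|y'|^2-2\langle y,y'\rangle.$$

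\begin{defin}
A \emph{divisor with coefficients in a cone} $Y$ is a formal sum $D=\sum y_iC_i$, where $y_i\in Y$, and $C_i$ are distinct irreducible curves. For an ordinary divisor $H$, we set
$$D\cdot D:=\sum_{i,j}(C_i\cdot C_j)\langle y_i,y_j\rangle,\qquad \|D\cdot H\|:=\sup_{z\in Y,\,|z|\leqslant1}\ \sum_i(C_i\cdot H)\langle y_i,z\rangle.$$
\end{defin}

\begin{theor}\label{thcone}
Let $Y$ be the cone over a spherical building, or over a finite connected metric graph with no cycles shorter than $2\pi$. For every divisor $D$ with coefficients in $Y$ and every nef $\R$-divisor $H$ on a complex surface,
$$(D\cdot D)\,(H\cdot H)\leqslant\|D\cdot H\|^2.\eqno{(**)}$$
\end{theor}

\begin{exa}\label{exfano}
In characteristic 2, blow up the seven points of the plane defined over $\mathbb F_2$. The seven lines become $(-2)$-curves. Together with the exceptional curves, they have the incidence graph $\Delta$ of the Fano plane as their dual graph. With edges of length $\pi/3$, this graph is a spherical building.

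Give each of the 14 curves the coefficient that points to its own vertex of $\Delta$, of length $1$ for the lines and $3/2$ for the exceptional curves. Then
$$D\cdot D=7\cdot(-2)+7\cdot\tfrac94\cdot(-1)+2\cdot21\cdot\tfrac32\cdot\tfrac12=\tfrac74>0,$$
while $\|D\cdot H\|=0$ for the pullback $H$ of a line (see Section \ref{ssappl}). So $(**)$ fails. This matrix satisfies the Hodge index theorem, but the same numbers cannot occur over $\C$, even approximately and up to a factor. Other finite planes give such examples in every characteristic.
\end{exa}

\subsection{Consequences}
Call a symmetric matrix \emph{approximable} if it is a limit of matrices $(a_ia_j\,C_i\cdot C_j)$, where $a_i>0$, and $C_i$ are distinct irreducible curves on a complex surface. The surface and the genera of the curves may vary arbitrarily.

\begin{theor}\label{thgirth}
Let $A$ be the adjacency matrix of a finite connected $k$-regular simple graph of girth $g$, with $k\geqslant2$. The matrix $A-cI$ is approximable for $c\geqslant k$, and is not approximable for $c<k\cos(2\pi/g)$.
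\end{theor}

The Hodge index theorem only requires $c$ to be at least the second eigenvalue of $A$. For the graphs of \cite{lps}, this eigenvalue is at most $2\sqrt{k-1}$, and $g\to\infty$ with $k$ fixed. So the Hodge index theorem allows the whole interval $2\sqrt{k-1}\leqslant c<k$, and every $c$ in it is excluded once $g$ is large. What survives in the limit is just the negative semidefinite case.

The answer to Problem \ref{probl}.2 is similar:

-- limits of rescaled tropicalizations of irreducible surfaces satisfy an Alexandrov--Fenchel inequality for piecewise linear maps to buildings (Theorem \ref{thtrop});

-- Hirzebruch's inequality for line arrangements, in its strong form, holds for rank 3 matroids whose classes are merely limits in the sense of Huh (Theorem \ref{thmatr});

-- some fan in $\R^4$ satisfies the Hodge index theorem, but is not such a limit (Theorem \ref{thr4}).

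Sections 2 and 3 prove Theorem \ref{main}. Sections 4 and 5 treat the two parts of Problem \ref{probl}.

\subsection{Earlier work}
Points of the cone over the building of $GL_r(\C)$ are real filtrations of $\C^r$. For this cone, the case $\|D\cdot H\|=0$ of $(**)$ is essentially the Bogomolov--Gieseker inequality for filtered constant local systems; see Simpson \cite{sim} and Mochizuki \cite{moch}. Panov \cite{pan} and de Borbon--Panov \cite{dbp} used the parabolic version of that inequality to study complex arrangements. These results need a configuration of complex subspaces as an input. Our applications require other targets: the cone over the dual graph itself, or over the matroid whose realizability is in question.

The analytic tool is the Bochner formula of Siu and Sampson \cite{siu,sam}. Gromov and Schoen \cite{gs} extended it to locally finite buildings, and Breiner, Dees and Mese \cite{bdm} to all Euclidean buildings. It is usually applied to equivariant maps in order to study fundamental groups (see \cite{bddm} for the quasiprojective case). We apply it to a Dirichlet problem with no monodromy, in order to compare two K\"ahler metrics.

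Inequalities of the shape $(*)$ are known as nonlinear spectral gaps. That a graph may have a smaller gap with respect to its own cone than with respect to $\R$ is known from \cite{in} for projective planes, and from \cite{grom,kon} for expanders of large girth.

\section{Harmonic maps and K\"ahler potentials}

\subsection{Barycenters and energy}
Let $Y$ be a CAT(0) space. For a probability measure $\mu=\sum m_i\delta_{x_i}$ on $Y$, the function $\sum m_i\dist^2(x_i,\cdot)$ has a unique point of minimum, the \emph{barycenter} $b(\mu)$. It lies in every closed ball containing all $x_i$. We need two more of its properties \cite[Proposition 4.4 and Theorem 6.3]{sturm}:

(B1) $\sum m_i\dist^2(x_i,z)\geqslant\sum m_i\dist^2(x_i,b(\mu))+\dist^2(z,b(\mu))$ for all $z\in Y$.

(B2) The map $b$ is 1-Lipschitz for the $L^1$ transport distance. In particular, if $\mu-\mu'=\sum c_{ij}(\delta_{x_i}-\delta_{x_j})$, then $\dist(b(\mu),b(\mu'))\leqslant\sum|c_{ij}|\dist(x_i,x_j)$.

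\vspace{1ex}

Let $\Omega$ be a relatively compact open set with smooth boundary in a Riemannian manifold. We use the following facts from \cite[Sections 1.9, 1.12 and 2.2--2.4]{ks}.

-- Every map $u\in W^{1,2}(\Omega,Y)$ has a trace on $\partial\Omega$, and an integrable nonnegative symmetric 2-tensor $\pi_u$ such that $\pi_u(v,v)$ is the squared speed of $u$ in the direction $v$. These do not depend on the metric of $\Omega$. The energy of $u$ is the integral of $\operatorname{tr}\pi_u$.

-- If $F:Y\to\R$ is 1-Lipschitz, then $F\circ u\in W^{1,2}(\Omega)$, its trace is $F$ composed with the trace of $u$, and $(d(F\circ u))^2\leqslant\pi_u$.

-- Among the maps with the same trace as $u$, there is a unique one of least energy. It is called \emph{harmonic}, and is locally Lipschitz in $\Omega$. Its image lies in every closed ball containing the image of $u$, because the projection onto a ball is 1-Lipschitz.

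\vspace{1ex}

Let now $\Omega$ lie in a complex surface. We normalize $d^c$ by $dd^c=\frac{i}{2\pi}\partial\bar\partial$. The rule $df\otimes df\mapsto df\wedge d^cf$ defines a linear map from symmetric tensors to real $(1,1)$-forms, and this map preserves nonnegativity. Denote the image of $\pi_u$ by $e(u)$. Up to a universal factor, the energy with respect to a K\"ahler form $\omega$ is
$$\En_\omega(u):=\int_\Omega e(u)\wedge\omega.$$
Note that it is linear in $\omega$.

\subsection{Monotonicity of energy}

\begin{utver}\label{mono}
Let $Y$ be as in Theorem \ref{main}. Let $\omega$ and $\omega'=\omega+dd^c\chi$ be K\"ahler forms on $\bar\Omega$, where $\chi\geqslant0$ is smooth and compactly supported in $\Omega$. If $u:\Omega\to Y$ is harmonic for $\omega'$, then $\En_\omega(u)\leqslant\En_{\omega'}(u)$.
\end{utver}

The difference of the two energies is $\int e(u)\wedge dd^c\chi$. So we have to prove that $dd^ce(u)\geqslant0$ as a distribution. For a harmonic map $u=(u_a)$ to a Euclidean space,
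$$dd^ce(u)=-\sum\nolimits_a(dd^cu_a)^2\geqslant0,$$
because each $dd^cu_a$ is a primitive real $(1,1)$-form. For a symmetric space, the inequality is the Siu--Sampson formula \cite{sam}. For a building, we deduce it from the following regularity theorem.

\begin{theor}[\cite{gs}, \cite{bdm}]\label{split}
Let $u$ be a harmonic map to a Euclidean building $Y$. At every point $p$ of its domain, at least one of the following holds:

i) the Lipschitz constant of $u$ on the ball of radius $s$ around $p$ tends to $0$ as $s\to0$;

ii) a neighborhood of $p$ is mapped to a convex subset of $Y$ isometric to $\R^m\times Y'$, where $m\geqslant1$, and $Y'$ is a Euclidean building of dimension $\dim Y-m$.
\end{theor}

Here (i) holds where $u$ is locally constant or has order greater than one, by the monotonicity formula and the Lipschitz estimate (\cite[Section 2]{gs}, \cite[Theorem 2.4.6]{ks}). Part (ii) is the local product structure at points of order one: see \cite[Sections 5--6]{gs} for locally finite buildings, and \cite[Section 6]{bdm} in general.

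\begin{proof}[Proof of Proposition \ref{mono} for a building]
We use the metric $\omega'$, and choose $K\geqslant 0$ such that $2\operatorname{Ric}\geqslant-K$. Put $w:=\operatorname{tr}\pi_u$. We prove the following three statements together, by induction on $\dim Y$.

(a) The tensor $\pi_u$ is continuous and belongs to $W^{1,2}_{loc}$.

(b) The function $q$, equal to $|\nabla\pi_u|^2/4w$ where $w>0$ and to $0$ elsewhere, is locally integrable, and $\Delta w\geqslant2q-Kw$ weakly.

(c) $dd^ce(u)\geqslant0$ weakly.

Given (a), we have $\nabla\pi_u=0$ almost everywhere on $\{w=0\}$, so $|\nabla\pi_u|=2\sqrt{wq}$ almost everywhere.

For a Euclidean target, $q\leqslant|\nabla^2u|^2$, so (b) follows from Bochner's formula. If the statements hold for $u'$ and $u''$, they hold for $u=(u',u'')$: indeed, $\pi_u=\pi_{u'}+\pi_{u''}$, and $q\leqslant q'+q''$ by the Cauchy--Schwarz inequality. By induction, they therefore hold near every point of type (ii). At a point of type (i), the tensor $\pi_u$ tends to zero. Hence $\pi_u$ is continuous on $\Omega$, and (a)--(c) hold on the open set $\{w>0\}$. It remains to extend them across $\{w=0\}$.

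Take a smooth nondecreasing function $\rho$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, and put $\rho_\eps:=\rho(w/\eps)$. For $\xi\in C_c^\infty(\Omega)$, the function $\xi^2\rho_\eps$ is bounded, belongs to $W^{1,2}$, and has compact support in $\{w>0\}$. Test (b) with it. Since $\langle\nabla\rho_\eps,\nabla w\rangle\geqslant0$ and $|\nabla w|\leqslant C\sqrt{wq}$, we get
$$2\int\xi^2\rho_\eps q\leqslant K\int\xi^2w+C\int|\xi|\,|\nabla\xi|\,\rho_\eps\sqrt{wq}.$$
By the Cauchy--Schwarz inequality, $\int\xi^2\rho_\eps q$ is bounded as $\eps\to0$. Thus $q\in L^1_{loc}(\Omega)$.

The gradient of $\rho_\eps$ is supported in $\{\eps\leqslant w\leqslant2\eps\}$, and is at most $C\sqrt{q/\eps}$ there. Therefore
$$|\pi_u|\,|\nabla\rho_\eps|\leqslant C\sqrt{\eps q}\to0\ \mbox{ in }L^2_{loc},\qquad |\nabla\pi_u|\,|\nabla\rho_\eps|\leqslant Cq\cdot1_{\{\eps\leqslant w\leqslant2\eps\}}\to0\ \mbox{ in }L^1_{loc}.$$
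By the first estimate, $\rho_\eps\pi_u$ converges to $\pi_u$ in $W^{1,2}_{loc}(\Omega)$, which proves (a).

Finally, let $\xi\geqslant0$ belong to $C^\infty_c(\Omega)$. Testing (b) and (c) with $\xi\rho_\eps$ gives
$$-\int\langle\nabla(\xi\rho_\eps),\nabla w\rangle\geqslant\int\xi\rho_\eps(2q-Kw),\qquad-\int d(\xi\rho_\eps)\wedge d^ce(u)\geqslant0.$$
By the second estimate, the terms containing $\nabla\rho_\eps$ tend to zero. In the limit we get (b) and (c) on $\Omega$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We remove a thin neighborhood of $H$ from the surface, and map the resulting boundary to $Y$ so that its part around $D_i$ goes to $x_i$. The two sides of $(*)$ will appear as the energies of extensions of this map, measured in two K\"ahler metrics. Proposition \ref{mono} will compare them.

\subsection{Reduction to normal crossings}

\begin{lemma}\label{reduct}
It is enough to prove $(*)$ when $H$ is ample and $D_i=a_iC_i$, where $a_i>0$, and $C_i$ are the components of a simple normal crossing divisor.
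\end{lemma}

\begin{proof}
Splitting $D_i$ into its components, all with the same point $x_i$, changes neither side of $(*)$.

Next, blow up a point at which $D_i$ has multiplicity $\mu_i$, with $\mu:=\sum\mu_i>0$. The pullback of $H$ is the sum of the strict transforms of the divisors $D_i$ and of $D_0:=\mu F$, where $F$ is the exceptional curve. Assign to $D_0$ the point $x_0:=b(\sum\mu_i\delta_{x_i}/\mu)$. The left hand side of $(*)$ does not change, and the right hand side changes by
$$\mu\sum_i\mu_i\dist^2(x_i,x_0)-\sum_{i<j}\mu_i\mu_j\dist^2(x_i,x_j).$$
This number is nonpositive: put $z=x_j$ in (B1), and average over $j$ with the weights $\mu_j/\mu$. So $(*)$ on the blow-up implies $(*)$ on the original surface, and we may assume simple normal crossings.

Finally, add a general very ample curve with a coefficient $\eps>0$ and an arbitrary point of $Y$. This makes $H$ ample. It does not decrease the left hand side, and increases the right hand side by $O(\eps)$.
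\end{proof}

From now on we work in the setting of the lemma, on a surface $X$, and put $U:=X\setminus\bigcup C_i$. Let $s_i$ be a section of $\mathcal O(C_i)$ that defines $C_i$. Since $H$ is ample, we can choose Hermitian metrics on these bundles so that the functions
$$\tau_i:=-a_i\log|s_i|^2,\qquad\psi:=\sum\tau_i$$
are positive, and $dd^c\psi$ extends from $U$ to a K\"ahler form $\omega$ on $X$ in the class of $H$. As currents on $X$, we have $dd^c\psi=\omega-[H]$. Write $\gamma:=d\psi\wedge d^c\psi$ and $\gamma_i:=d\tau_i\wedge d^c\tau_i$.

Let $N\to\infty$ run over regular values of $\psi$. The sets $\Omega_N:=\{\psi<N\}$ are relatively compact in $U$. Fix any $x_0\in Y$, and define Lipschitz maps $u_N:\bar\Omega_N\to Y$ by
$$u_N:=b\Bigl(\sum_i\frac{\tau_i}{N}\,\delta_{x_i}+\Bigl(1-\frac{\psi}{N}\Bigr)\delta_{x_0}\Bigr).$$

\subsection{The upper bound} Denote the right hand side of $(*)$ by $R$.

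\begin{lemma}\label{upper}
For every $\eps>0$, there are K\"ahler forms $\omega_N=\omega+dd^c\chi_N$ on $\bar\Omega_N$, with $\chi_N\geqslant0$ compactly supported in $\Omega_N$, such that
$\limsup N\,\En_{\omega_N}(u_N)\leqslant R+\eps$.
\end{lemma}

\begin{proof}
We use two small numbers $\kappa$ and $\eta$. The constants $C$ may depend on $\kappa$, but not on $\eta$ or $N$.

\vspace{1ex}

1. \emph{The metric.} Choose a smooth nondecreasing function $g:[0,1]\to(0,1]$, equal to $1$ near $1$, with $\int_0^1g\leqslant\eta$. Put $\chi_N:=\int_\psi^N(1-g(t/N))\,dt$. This function is nonnegative and compactly supported in $\Omega_N$, and the form
$$\omega_N=g(\psi/N)\,\omega+N^{-1}g'(\psi/N)\,\gamma$$
is positive. By Stokes' theorem, the coarea formula and the equality $\gamma^2=0$,
$$\int_{\Omega_N}\omega\wedge\omega_N=\int_{\Omega_N}\omega^2\leqslant H^2,\qquad\int_{\Omega_N}\gamma\wedge\omega_N=\int_0^Ng(t/N)\Bigl(\int_{\Omega_t}\omega^2\Bigr)dt\leqslant\eta NH^2.\eqno{(1)}$$

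2. \emph{The crossings.} Around every point $p\in C_i\cap C_j$, $i<j$, take a bidisc $V_p=\{|z_1|,|z_2|<s\}$, $s<1$, in which $C_i=\{z_1=0\}$ and $C_j=\{z_2=0\}$. We take the bidiscs disjoint, and such that $\bar V_p$ meets no other curve $C_k$.

Write $z_k=\exp(-l_k/2+\sqrt{-1}\,\theta_k)$, and put
$$d\lambda:=dl_1\wedge d^cl_1\wedge dl_2\wedge d^cl_2=(2\pi)^{-2}\,dl_1\,dl_2\,d\theta_1\,d\theta_2.$$
In the coordinates $(l,\theta)$, we have $d\tau_i=a_idl_1+O(s)$ and $d\psi=a_idl_1+a_jdl_2+O(s)$. Hence $\gamma_i\wedge\gamma=(a_i^2a_j^2+O(s))\,d\lambda$. Fix $s$ so small that, on $V_p$,
$$\frac{\partial\psi}{\partial l_1}\geqslant\frac{a_i}{2},\qquad\gamma_i\wedge\gamma\leqslant(1+\kappa)\,a_ia_j^2\,\frac{\partial\psi}{\partial l_1}\,d\lambda.$$
Since $\gamma_i\leqslant C(dl_1\wedge d^cl_1+\omega)$, we also have $\gamma_i\wedge\omega\leqslant Ce^{-l_2}d\lambda+C\omega^2$.

We integrate over $V_p\cap\Omega_N$, first with respect to $l_1$. As $\psi$ is increasing in $l_1$,
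$$\int N^{-1}g'(\psi/N)\frac{\partial\psi}{\partial l_1}\,dl_1\leqslant1,\qquad\int g(\psi/N)\,dl_1\leqslant\frac{2\eta N}{a_i}.$$
The variable $l_2$ ranges within $(0,\,N/a_j+C)$. So
$$\int_{V_p\cap\Omega_N}\gamma_i\wedge\omega_N\leqslant(1+\kappa)\,a_ia_jN+C(\eta N+1).\eqno{(2)}$$

3. \emph{The map.} The differential of the measure that defines $u_N$ is $N^{-1}$ times
$$d\tau_i\,(\delta_{x_i}-\delta_{x_j})+d\psi\,(\delta_{x_j}-\delta_{x_0})+\sum_{k\ne i,j}d\tau_k\,(\delta_{x_k}-\delta_{x_j}).$$
On $V_p$, the forms $d\tau_k$ in the last sum are bounded. So (B2) gives
$$N^2e(u_N)\leqslant(1+\kappa)\dist^2(x_i,x_j)\,\gamma_i+C(\gamma+\omega)\quad\mbox{on }V_p\cap\Omega_N.$$
Near every point of the compact set $X\setminus\bigcup V_p$, at most one of the forms $d\tau_k$ is unbounded. Calling it $d\tau_j$, we get in the same way $N^2e(u_N)\leqslant C(\gamma+\omega)$ on $\Omega_N\setminus\bigcup V_p$.

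Multiply these estimates by $\omega_N$, and integrate using (1) and (2). The sum of $a_ia_j$ over $p\in C_i\cap C_j$ is $D_i\cdot D_j$, so
$$\limsup N\,\En_{\omega_N}(u_N)\leqslant(1+\kappa)^2R+C\eta.$$
It remains to choose $\kappa$, and then $\eta$.
\end{proof}

\subsection{The lower bound} Denote the left hand side of $(*)$ by $L$.

\begin{lemma}\label{lower}
Let $v_N\in W^{1,2}(\Omega_N,Y)$ be locally Lipschitz maps with the same traces as $u_N$, and with images in a fixed ball. Then $\liminf N\,\En_\omega(v_N)\geqslant L$.
\end{lemma}

\begin{proof}
Passing to a subsequence, we may assume that $N\En_\omega(v_N)$ has a finite limit, so that $\En_\omega(v_N)\to0$.

\vspace{1ex}

1. \emph{Away from $H$, the map is almost constant.} Fix a coordinate ball $B\Subset U$. Integrating the speed of $v_N$ along segments, we get the Poincar\'e inequality
$$\iint_{B\times B}\dist^2(v_N(p),v_N(p'))\,dp\,dp'\leqslant C\,\En_\omega(v_N).$$
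So, for suitable $z_N\in v_N(B)$, the functions $f_N:=\dist(v_N,z_N)$ tend to $0$ in $L^2(B)$. They are uniformly bounded, and $df_N\wedge d^cf_N\leqslant e(v_N)$. Since $U$ is connected, it follows that $f_N\to0$ in $L^2_{loc}(U)$.

\vspace{1ex}

2. \emph{The flux through the boundary.} Choose smooth functions $0\leqslant\zeta_i\leqslant1$ on $X$ with disjoint supports, such that the support of $\zeta_i$ misses $C_j$ for $j\ne i$. We can make the numbers $m_i:=a_i\int_{C_i}\zeta_i\omega$ positive and arbitrarily close to $D_i\cdot H$.

The form $\Theta_i:=d(\zeta_i\,d^c\psi\wedge\omega)=(d\zeta_i\wedge d^c\psi+\zeta_i\omega)\wedge\omega$ is integrable on $U$. Its integral equals $m_i$, because $dd^c\psi=\omega-[H]$. For a regular value $t$ of $\psi$, the form $\zeta_i\,d^c\psi\wedge\omega$ defines a nonnegative measure on $\partial\Omega_t$. Its mass $\int_{\Omega_t}\Theta_i$ tends to $m_i$ as $t\to\infty$. By the coarea formula,
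$$\int_{\Omega_N}\zeta_i\,\gamma\wedge\omega=(m_i+o(1))\,N.\eqno{(3)}$$

3. \emph{The cost of reaching $x_i$.} The functions $\tau_j$, $j\ne i$, are bounded on the support of $\zeta_i$. So, on the part of $\partial\Omega_N$ in this support, $u_N$ is within $O(1/N)$ of $x_i$, and the trace of $f_N$ equals $\dist(x_i,z_N)+O(1/N)$. Also $\int_{\Omega_N}f_N\Theta_i\to0$ by step 1. Stokes' theorem gives
$$\int_{\Omega_N}\zeta_i\,df_N\wedge d^c\psi\wedge\omega=\int_{\partial\Omega_N}f_N\,\zeta_i\,d^c\psi\wedge\omega-\int_{\Omega_N}f_N\Theta_i=m_i\dist(x_i,z_N)+o(1).$$
By the Cauchy--Schwarz inequality and (3),
$$N\int_{\Omega_N}\zeta_i\,e(v_N)\wedge\omega\ \geqslant\ N\int_{\Omega_N}\zeta_i\,df_N\wedge d^cf_N\wedge\omega\ \geqslant\ m_i\dist^2(x_i,z_N)-o(1).$$
Sum over $i$, and let $m_i\to D_i\cdot H$. Since the points $z_N$ stay in a fixed ball, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
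Take the forms $\omega_N$ of Lemma \ref{upper}, and let $v_N$ be the $\omega_N$-harmonic map with the same trace as $u_N$. By Proposition \ref{mono} and the minimality of $v_N$,
$$\En_\omega(v_N)\leqslant\En_{\omega_N}(v_N)\leqslant\En_{\omega_N}(u_N).$$
The images of $v_N$ lie in any closed ball containing $x_0,\ldots,x_r$. So Lemmas \ref{upper} and \ref{lower} give $L\leqslant R+\eps$ for every $\eps>0$.
\end{proof}

\section{Cones and dual graphs}

\subsection{From buildings to graphs}
The cone over a spherical building is a Euclidean building \cite[Section 2]{klm}. Its apartments are Euclidean vector spaces, and any two vectors lie in one of them.

One-dimensional spherical buildings are \emph{generalized $m$-gons}: bipartite graphs of diameter $m$ and girth $2m$ with no vertices of degree less than 2, metrized so that edges have length $\pi/m$. Any two edges lie in an apartment, that is, in a cycle of length $2\pi$. The following is Tits' free construction \cite{tits}; in it, we count distances in edges.

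\begin{lemma}\label{free}
Let $m\geqslant3$. Every connected bipartite graph $\Gamma$ with no cycles shorter than $2m$ is a subgraph of a generalized $m$-gon $\Delta$, such that $\min(\dist_\Delta,m-1)=\min(\dist_\Gamma,m-1)$ on $\Gamma$.
\end{lemma}

\begin{proof}
Attach a new pendant edge to every vertex, and then join every pair of vertices at distance $m+1$ by a new path of length $m-1$. The graph stays bipartite, and the old distances, truncated at $m-1$, do not change. A cycle through exactly one new path has length at least $2m$. A cycle through several of them has even length greater than $2m-2$.

Iterate this, and take the union. It has no cycles shorter than $2m$ and no vertices at distance $m+1$, and all its vertices have infinite degree. So it is a generalized $m$-gon.
\end{proof}

\begin{lemma}\label{graphcone}
The inequality $(*)$ holds if $Y$ is the cone over a finite connected metric graph $\Gamma$ with no cycles shorter than $2\pi$.
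\end{lemma}

\begin{proof}
Replace every edge of length $\ell$ by a path of $2\lceil m\ell/2\pi\rceil$ edges of length $\pi/m$. Embed the resulting bipartite graph into a generalized $m$-gon by Lemma \ref{free}, and let $Y_m$ be the cone over the latter. The distances in $\Gamma$, truncated at $\pi$, change by a factor that tends to $1$ uniformly as $m\to\infty$. So the same is true of the induced maps $Y\to Y_m$.

These maps define an isometric embedding of $Y$ into the ultralimit $Y_\infty$ of the cones $Y_m$, based at their vertices. The space $Y_\infty$ is CAT(0) \cite[II.3.10]{brh}, and $Y$, being complete and geodesic, is closed and convex in it.

We may assume that not all $D_i\cdot H$ vanish. Apply Theorem \ref{main} to the images of the points $x_i$ in $Y_m$. The infimum is attained at their barycenter $z_m$, and $|z_m|$ is bounded. The limit point $z_\infty\in Y_\infty$ satisfies $\sum(D_i\cdot H)\dist^2(x_i,z_\infty)\leqslant R$. Its projection onto $Y$ is at least as close to every $x_i$.
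\end{proof}

\begin{proof}[Proof of Theorem \ref{thcone}]
By continuity, we may assume that $H$ is ample. For small $a>0$, the divisor $H-a\sum C_i$ is ample too. So it is numerically equivalent to an effective $\R$-divisor $D_0$ that contains none of the curves $C_i$.

Apply $(*)$ to $D_0$ and $D_i:=aC_i$, with the points $x_0:=0$ and $x_i:=y_i/a$. Put $S:=\sum(D_i\cdot H)|x_i|^2$. The right hand side of $(*)$ equals $S-D\cdot D$, and the left hand side equals
$$S+\inf_z\Bigl(H^2|z|^2-2\sum(C_i\cdot H)\langle y_i,z\rangle\Bigr)=S-\|D\cdot H\|^2/H^2.$$
This gives $(**)$.
\end{proof}

\subsection{Regular graphs}

\begin{proof}[Proof of Theorem \ref{thgirth}]
Let $\Gamma$ be the graph, and $r$ the number of its vertices.

\vspace{1ex}

1. Let $c\geqslant k$ be rational, and let $M$ be a positive integer with $Mc\in\Z$. Take a stable curve whose dual graph is $\Gamma$ with every edge repeated $M$ times. It is a fiber of a family of curves with smooth projective total space (cf. \cite{win}). Its components have the intersection matrix $M(A-kI)$. Blowing up $M(c-k)$ general points on each of them, we get $M(A-cI)$. Irrational $c$ are limits of rational ones.

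\vspace{1ex}

2. Give every edge of $\Gamma$ the length $2\pi/g$. Let $Y$ be the cone over $\Gamma$, and let $y_i$ be the unit vector of the $i$-th vertex. We claim that $\sum_i\langle y_i,z\rangle\leqslant0$ for all $z\in Y$.

By continuity, we may assume that $z$ is a point of an edge that cuts off a fraction $s\notin\frac12\Z$ of it. Non-backtracking paths from $z$ that are shorter than $g/2$ edges are geodesics with distinct ends. So, for every $t\in s+\Z$ with $|t|<g/2$, we get $(k-1)^{\lfloor|t|\rfloor}$ vertices, each contributing $\cos(2\pi t/g)$ to the sum. Every other vertex contributes $-1$.

There are exactly $g$ such values of $t$, so their cosines add up to $0$. The cosine is positive exactly for $|t|<g/4$, and the multiplicity is nondecreasing in $|t|$. The claim follows.

\vspace{1ex}

3. Assume that $c<k$, and that matrices $(a_ia_jC_i\cdot C_j)$ tend to $A-cI$. Then $H:=\sum a_iC_i$ is eventually positive on every $C_i$, and hence nef. Apply $(**)$ to $H$ and $D:=\sum(a_iy_i)C_i$. In the limit, $H\cdot H$ tends to $r(k-c)>0$, and $\|D\cdot H\|$ tends to $0$ by step 2. So the limit of $D\cdot D$, which is $r(k\cos(2\pi/g)-c)$, is nonpositive.
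\end{proof}

\begin{exa}
1. The bound is attained by the boundaries of the toric surfaces $\mathbb P^2$ and $\mathbb P^1\times\mathbb P^1$, and by the hexagon on the del Pezzo surface of degree 6. For every $k$, it is attained by $k$ horizontal and $k$ vertical lines on $\mathbb P^1\times\mathbb P^1$.

2. The lines on the del Pezzo surface of degree 5 form the Petersen graph. Here $c=1$, and the bound is $3\cos(2\pi/5)=0.927\ldots$
\end{exa}

\section{Tropical surfaces}

\subsection{Formalism}
Let $T$ be a two-dimensional tropical fan in $\R^n$ with positive weights. Piecewise linear and piecewise quadratic functions are assumed continuous, and homogeneous polynomial on the cones of some rational fan.

We use the corner locus operator $\delta$ of \cite{estpoly}, as in \cite[Section 4.1]{est}. For a piecewise quadratic function $Q$, the number $\delta^2(Q\cdot T)/2$ is linear in $Q$, and depends only on the restriction of $Q$ to $T$. For piecewise linear $m$ and $m'$, we write $(m\cdot m')_T:=\delta^2(mm'\cdot T)/2$. This pairing has the following standard properties.

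-- It vanishes if $m$ is linear.

-- If $T=\Trop S$, it equals the intersection number of the closure of $S$ with the divisors of $m$ and $m'$, in any smooth projective toric variety on whose cones both functions are linear \cite[Section 6.7]{ms}. Here the divisor of $m$ is $\sum m(v_\rho)D_\rho$, where $v_\rho$ are the primitive generators of the rays.

-- If $h$ is convex, then $\delta(h\cdot T)$ is a tropical curve with nonnegative weights $w_v$ on primitive vectors $v$, and $(m\cdot h)_T=\sum w_v\,m(v)$. We use this formula to define $(m\cdot h)_T$ for every continuous positively homogeneous $m$. It is monotone in $m|_T$.

\begin{defin}
The fan $T$ is \emph{approximable} if there are irreducible surfaces $S_j\subset\CC^n$, possibly singular, and numbers $c_j>0$, such that $c_j(m\cdot m')_{\Trop S_j}\to(m\cdot m')_T$ for all piecewise linear $m$ and $m'$.
\end{defin}

\begin{defin}
Let $Y$ be the cone over a spherical building. A map $\varphi:\R^n\to Y$ is \emph{piecewise linear} if it sends every cone of some complete rational fan linearly to an apartment. For such a map and a convex piecewise linear function $h$, we set
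$$(\varphi\cdot\varphi)_T:=\delta^2(|\varphi|^2\cdot T)/2,\qquad\|\varphi\cdot h\|_T:=\sup_{z\in Y,\,|z|\leqslant1}(\langle\varphi,z\rangle\cdot h)_T.$$
\end{defin}

\begin{rem}\label{rempl}
1. On a simplicial fan, one can define $\varphi$ by any values $\varphi(v_\rho)$, provided that the values on the rays of each cone lie in a common apartment. If $m_\rho$ is the piecewise linear function equal to $1$ at $v_\rho$ and to $0$ on the other rays, then
$$|\varphi|^2=\sum\langle\varphi(v_\rho),\varphi(v_{\rho'})\rangle\,m_\rho m_{\rho'}.$$

2. For $|z|\leqslant1$, the function $\langle\cdot,z\rangle$ is 1-Lipschitz on $Y$. Indeed, for $|z|=1$, we have $\langle y,z\rangle=\lim_{t\to\infty}(t-\dist(y,tz))$.
\end{rem}

\begin{theor}\label{thtrop}
If $T$ is approximable, then, for all $\varphi$ and $h$ as above,
$$(\varphi\cdot\varphi)_T\,(h\cdot h)_T\leqslant\|\varphi\cdot h\|_T^2.$$
\end{theor}

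For $Y=\R$, this is the Alexandrov--Fenchel inequality of \cite[Section 4.2]{est} with one convex argument.

\begin{proof}
1. Let first $T=\Trop S$. Choose a smooth projective fan $\Sigma$ on whose cones $\varphi$ and $h$ are linear, and let $X$ be a resolution of the closure of $S$ in the toric variety of $\Sigma$. Let $C_i\subset X$ be the curves over the toric boundary, and let $v_i\in\Z^n$ be the vector of the orders of the coordinates along $C_i$. (The opposite sign convention for $\Trop$ makes no difference.)

The divisor of a function $m$, linear on the cones of $\Sigma$, pulls back to $\sum m(v_i)C_i$. In particular, $H:=\sum h(v_i)C_i$ is nef, and $H\cdot H=(h\cdot h)_T$. Put $D:=\sum\varphi(v_i)C_i$.

If $C_i$ and $C_j$ have a common point, then $v_i$ and $v_j$ lie in the cone whose orbit contains the image of this point. In this case,
$$\langle\varphi(v_i),\varphi(v_j)\rangle=\sum\langle\varphi(v_\rho),\varphi(v_{\rho'})\rangle\,m_\rho(v_i)\,m_{\rho'}(v_j).$$
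Multiplying by $C_i\cdot C_j$ and summing, we get $D\cdot D=(\varphi\cdot\varphi)_T$ by Remark \ref{rempl}.1.

Further, $(m\cdot h)_T=\sum(C_i\cdot H)\,m(v_i)$ if $m$ is linear on the cones of $\Sigma$. The right hand side does not change when we blow up $X$. Refining $\Sigma$, we get this equality for all piecewise linear $m$, and then for all continuous homogeneous $m$ by approximation. So $\|D\cdot H\|=\|\varphi\cdot h\|_T$, and $(**)$ is the required inequality.

\vspace{1ex}

2. In general, apply step 1 to the surfaces $S_j$, and multiply by $c_j^2$. The left hand sides converge by Remark \ref{rempl}.1. The functionals $m\mapsto c_j(m\cdot h)_{\Trop S_j}$ are nonnegative measures on the unit sphere, and converge on a dense space of functions. So they converge uniformly on every bounded equicontinuous family. By Remark \ref{rempl}.2, the functions $\langle\varphi,z\rangle$, $|z|\leqslant1$, form such a family. Thus the right hand sides converge too.
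\end{proof}

\subsection{Applications}\label{ssappl}
The simplest engineered complete intersections are complements of hyperplane arrangements \cite{est}. Their tropical fans are defined for all matroids, representable or not.

Let $M$ be a simple matroid of rank 3 on a set $E$. We call its elements points, and its flats of rank 2 lines. For $A\subset E$, let $e_A$ be the image of the indicator vector of $A$ in $\R^E/\R(1,\ldots,1)$. The \emph{Bergman fan} $B_M$ consists of the cones spanned by $e_p$ and $e_\ell$, for all incident points $p$ and lines $\ell$, with weights $1$. It is a subfan of the permutohedral fan, whose cones correspond to chains of proper nonempty subsets of $E$. So it defines a homology class $[B_M]$ in the permutohedral variety $X_E$.

Write $m_A$ for the function of the ray $e_A$, as in Remark \ref{rempl}.1, and $r_p$ for the number of lines through $p$. By the balancing condition, the only nonzero products of these functions on $B_M$ are
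$$m_p\cdot m_p=1-r_p,\qquad m_\ell\cdot m_\ell=-1,\qquad m_p\cdot m_\ell=1\ \mbox{ for }p\in\ell.$$
Fix $p_0\in E$. The convex function $\alpha(v):=v_{p_0}-\min_pv_p$ equals $\sum_{A\ni p_0}m_A$. On $B_M$, it satisfies $\alpha\cdot\alpha=\alpha\cdot m_p=1$ and $\alpha\cdot m_\ell=0$. Modulo the kernel of the pairing, $\alpha$ and the functions $m_\ell$ form an orthogonal basis, and subdividing a cone adds only negative directions. So $B_M$ always satisfies the Hodge index theorem.

\begin{theor}\label{thmatr}
Assume that no line of $M$ has more than $\frac23|E|$ points, and let $t_k$ be the number of lines with $k$ points. If $[B_M]$ is a limit of positive multiples of classes of irreducible surfaces in the complex variety $X_E$, then
$$t_2+\frac34\,t_3\ \geqslant\ |E|+\sum_{k\geqslant5}\Bigl(\frac{k^2}{4}-k\Bigr)t_k.$$
In particular, the class of a finite projective plane is never such a limit.
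\end{theor}

For matroids representable over $\C$, this is the strengthening of Hirzebruch's inequality \cite{hirz} due to Langer and Bojanowski \cite{lang,boj}; see also \cite{pan}.

\begin{proof}
1. By Lemma \ref{free} with $m=3$, the incidence graph of $M$ embeds into the incidence graph $\Delta$ of a projective plane. Let $y_p$ and $y_\ell$ be the corresponding unit vectors in the cone $Y$ over $\Delta$. Define $\varphi$ on the permutohedral fan by
$$\varphi(e_p):=y_p,\qquad\varphi(e_\ell):=\tfrac12|\ell|\,y_\ell,\qquad\varphi(e_A):=0\ \mbox{ for all other }A.$$
This is possible, because a chain contains at most one point and one line. As $\langle y_p,y_\ell\rangle=1/2$ for $p\in\ell$,
$$(\varphi\cdot\varphi)_{B_M}=\sum_p(1-r_p)+\sum_\ell\Bigl(-\frac{|\ell|^2}{4}+\frac{|\ell|^2}{2}\Bigr)=|E|+\sum_k\Bigl(\frac{k^2}{4}-k\Bigr)t_k.$$
We have to prove that this number is nonpositive.

\vspace{1ex}

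2. We claim that $\sum_p\langle y_p,z\rangle\leqslant0$ for all $z\in Y$. Every summand is linear on the sector over an edge of $\Delta$, so it is enough to take a vertex for $z$. Distinct points of the plane make the angle $2\pi/3$. So, for a point $z$, the sum is at most $1-(|E|-1)/2\leqslant0$. A point and a line make the angle $\pi/3$ or $\pi$. So, for a line $z$ containing $k$ points of $E$, the sum is $3k/2-|E|\leqslant0$.

\vspace{1ex}

3. Let $c_j[S_j]\to[B_M]$. Suppose that $S_j$ lies in the boundary divisor $D_A$, and take $p\notin A$. Then $S_j$ is disjoint from $D_p$. Since $\alpha\cdot m_p=1$ on $B_M$, this cannot happen for large $j$. So we may assume that $S_j$ meets the torus; let $T_j$ be the tropical fan of this intersection.

By Remark \ref{rempl}.2, for $|z|\leqslant1$,
$$\langle\varphi,z\rangle\leqslant\sum_p\langle y_p,z\rangle\,m_p+\sum_\ell\tfrac12|\ell|\,m_\ell.$$
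Pair this inequality with $\alpha$ on $T_j$. We have $c_j(m_p\cdot\alpha)_{T_j}\to1$ and $c_j(m_\ell\cdot\alpha)_{T_j}\to0$. So step 2 gives $c_j\|\varphi\cdot\alpha\|_{T_j}\to0$. On the other hand, $c_j(\alpha\cdot\alpha)_{T_j}\to1$ and $c_j(\varphi\cdot\varphi)_{T_j}\to(\varphi\cdot\varphi)_{B_M}$. Theorem \ref{thtrop} for $T_j$ now gives $(\varphi\cdot\varphi)_{B_M}\leqslant0$.

A finite projective plane satisfies the assumption on the sizes of lines. It has $t_2=0$ and $t_3\leqslant|E|$, so it violates the inequality.
\end{proof}

In $\R^3$, every two-dimensional tropical fan is dual to a polytope, and hence is proportional to the tropicalization of an irreducible surface. So the dimension in the next statement is the least possible.

\begin{theor}\label{thr4}
There is a two-dimensional tropical fan $T$ in $\R^4$, with 14 rays and 21 maximal cones, such that $T\setminus\{0\}$ is connected, $T$ satisfies the Hodge index theorem, and $T$ is not approximable.
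\end{theor}

\begin{proof}
Let $B\subset\R^6$ be the Bergman fan of the Fano plane. Take $\varphi$ from the preceding proof, with the Fano plane itself for $\Delta$. Then $(\varphi\cdot\varphi)_B=7/4$.

We claim that, for every $z\in Y$, there is a linear function $\lambda$ on $\R^6$ such that $\langle\varphi,z\rangle\leqslant\lambda$ on $B$. The scalar product is bilinear on any pair of sectors of $Y$. So it is enough to take a vertex of $\Delta$ for $z$, and to compare the values on the rays of $B$.

-- For $z=y_p$, put $\lambda(e_p)=3$ and $\lambda(e_{p'})=-1/2$ for $p'\ne p$. Consider $p$, the other points, the lines through $p$, and the other lines. The values of $\langle\varphi,z\rangle$ on them are $1,-\frac12,\frac34,-\frac32$, and those of $\lambda$ are $3,-\frac12,2,-\frac32$.

-- For $z=y_\ell$, put $\lambda(e_p)=4/3$ for $p\in\ell$ and $\lambda(e_p)=-1$ for $p\notin\ell$. Consider the points of $\ell$, the other points, $\ell$, and the other lines. The values of $\langle\varphi,z\rangle$ on them are $\frac12,-1,\frac32,-\frac34$, and those of $\lambda$ are $\frac43,-1,4,-\frac23$.

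In both cases $\sum_p\lambda(e_p)=0$, so $\lambda$ is well defined, and the claim is proved. It implies that $\|\varphi\cdot h\|_B=0$ for \emph{every} convex piecewise linear $h$.

A general integer linear map $P:\R^6\to\R^4$ is injective on the span of any two cones of $B$, and hence on $B$. Put $T:=P_*B$. Then $T\setminus\{0\}$ is connected. By the projection formula, intersection numbers on $T$ equal those of the pullbacks to $B$. So $T$ satisfies the Hodge index theorem.

Choose a complete simplicial fan in $\R^4$ that contains a subdivision of $T$ as a full subfan. Extend $\varphi\circ P^{-1}$ from $T$ to a piecewise linear map $\varphi':\R^4\to Y$, sending the rays outside $T$ to $0$. Let $h$ be the support function of a four-dimensional lattice polytope. Then $(h\cdot h)_T>0$, $(\varphi'\cdot\varphi')_T=7/4$, and $\|\varphi'\cdot h\|_T=\|\varphi\cdot(h\circ P)\|_B=0$. By Theorem \ref{thtrop}, $T$ is not approximable.
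\end{proof}

Our inequalities are necessary conditions for approximability, and we do not claim that they are sufficient.

\begin{quest}
1. Does $(*)$ hold for every CAT(0) space? Only Proposition \ref{mono} uses more than this about the target.

2. Is a matroid of rank 3 with an approximable Bergman fan always representable over $\C$?
\end{quest}

\end{document}
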